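\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[boxruled,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tset}{{\mathcal T}}
\newcommand{\aset}{{\mathcal A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\diam}{\operatorname{diam}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dm}{dem}

\begin{document}

\title{Bounding the Flow--Cut Gap of Low-Treewidth Graphs\\ via Effective Heights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The flow--cut gap of a graph is the largest ratio, over all capacities and demands, between the sparsest cut and the maximum concurrent flow. Gupta, Newman, Rabinovich and Sinclair conjectured that it is bounded on every proper minor-closed class. For graphs of treewidth $k$ this was proved in 2026 by OpenAI, through a compactness argument that gives no estimate in terms of $k$.

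We prove an explicit bound, and it is nearly single-exponential:
\begin{itemize}
\item[(i)] Every shortest-path metric of a graph of treewidth $k$ embeds into $\ell_1$ with distortion $2^{O(k\log k)}$.
\item[(ii)] Consequently, the flow--cut gap of such a graph is $2^{O(k\log k)}$, for arbitrary capacities and demands.
\end{itemize}
The main tool is a quantity that is conserved when a cut is sampled along a tree decomposition, which we call the \emph{effective height} of a vertex. It replaces the Markov flow theorem of Chlamt\'a\v{c}, Krauthgamer and Raghavendra, and it lets a direct argument take the place of compactness.
\end{abstract}

\section{Introduction}
An instance of the sparsest cut problem consists of a graph with edge capacities and of demands between pairs of vertices. One looks for a cut with the least ratio of crossing capacity to separated demand. This ratio bounds from above the fraction of all demands that can be routed simultaneously. The \emph{flow--cut gap} of the graph measures how far apart the two quantities can be. It is the integrality gap of the basic linear program for sparsest cut. It also equals the worst distortion, over all edge lengths, needed to embed the shortest-path metric into $\ell_1$~\cite{LLR,AR,GNRS}.

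On $n$-vertex graphs the gap can be as large as $\Theta(\log n)$. Gupta, Newman, Rabinovich and Sinclair~\cite{GNRS} conjectured that it is bounded on every class that excludes a fixed minor, and proved this for treewidth $2$, where the exact answer is $2$~\cite{CJLV,LR}. Bounds independent of $n$ followed for $k$-outerplanar graphs~\cite{CGNRS,CCELV} and for graphs of bounded pathwidth~\cite{LS,AFGN}. For treewidth $k$, Filtser et al.~\cite{FFIKLMZ} obtained $O(\sqrt{\log k\log n})$.

In September 2026, OpenAI announced proofs of the conjecture for planar graphs~\cite{OAIplanar} and for graphs of bounded treewidth~\cite{OAI}. The second proof shows that a finite bound $C_k$ exists, but does not estimate it. Two steps stand in the way. The proof passes to a limit of counterexamples along an ultrafilter. It also uses the Markov flow theorem of Chlamt\'a\v{c}, Krauthgamer and Raghavendra~\cite{CKR}, whose known loss in this setting is doubly exponential in $k$. This leaves the following question.
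\begin{quote}
How large can the flow--cut gap of a graph of treewidth $k$ be?
\end{quote}

\paragraph{Broader perspectives.}
Approximation algorithms for low treewidth have avoided this question by strengthening the linear program. Using Sherali--Adams relaxations, Chlamt\'a\v{c} et al.~\cite{CKR} obtained a factor $2^{2^k}$ in time $2^{O(k)}\poly(n)$, and Gupta, Talwar and Witmer~\cite{GTW} a factor $2$ in time $n^{O(k)}$. Chalermsook et al.~\cite{CKMSUV} gave a range of trade-offs, among them a factor $O(k^2)$ in time $2^{O(k)}\poly(n)$. Cohen-Addad, M\"omke and Verdugo~\cite{CMV} gave a factor $2$ in time $2^{2^{O(k)}}\poly(n)$. These results compare a cut with a stronger relaxation, so they do not say how much flow can be routed. Chalermsook et al.\ single out the embedding conjecture for bounded treewidth as the open geometric question behind this line of work.

\subsection{Our Results}

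\begin{theorem}\label{thm:main}
Let $G$ be a connected graph of treewidth at most $k\ge1$ with positive edge lengths. Its shortest-path metric embeds into $\ell_1$ with distortion at most $128N^{34}$, where $N=(k+1)!+O(k^3)$. In particular, the distortion is $2^{O(k\log k)}$.
\end{theorem}

To our knowledge this is the first explicit bound for treewidth $k$ that does not depend on $n$. We have not tried to optimize the exponent $34$.

\begin{corollary}\label{cor:gap}
The flow--cut gap of every graph of treewidth $k$ is $2^{O(k\log k)}$. If $H$ is a planar graph, the flow--cut gap of every $H$-minor-free graph is at most $2^{\poly(|V(H)|)}$.
\end{corollary}

So the basic linear program, with no lifting at all, has a guarantee exponentially better than the $2^{2^k}$ that was proved in~\cite{CKR} for a Sherali--Adams relaxation.

\subsection{Overview of Techniques}
We start from the construction of~\cite{OAI}. It keeps a list of $N$ real functions on the vertices, called \emph{particles}, and updates the list while descending a tree decomposition. Thresholding a particle gives a cut. Two particles that order the current bag in the same way can be averaged and then perturbed in opposite directions. This does not change the distribution of cuts on the bag, and the particles stay $N$-Lipschitz however often it is done. A perturbed particle is useful only while it is \emph{reserved}, that is, excluded from further averaging. Only boundedly many particles can be reserved at a time.

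Our first ingredient is a new way to show that two vertices are separated. We sample a cut from the top down, and we keep the index of the current particle as part of the state. For a vertex $z$ and a particle, we integrate over all thresholds the probability that $z$ will receive the label $1$. This gives a number $h$, the \emph{effective height} of $z$. It does not change while the particle is reserved. Moreover, if $h$ is at distance $\delta$ from all values of the particle on some bag, then $z$ is separated by at least $\delta$ from every vertex on the other side of that bag. No factor depending on $k$ is lost here.

The conservation of $h$ also means that the particle need not stay reserved until $z$ is reached. Suppose that its values near $h$ on one bag differ from its values near $h$ on a later bag. Then $h$ cannot be close to both, whatever happens afterwards.

Our second ingredient is an explicit schedule with $O(k^3)$ simultaneous reservations. Call a distance scale \emph{busy} at a bag if two vertices of the bag are at roughly that distance, and \emph{quiet} otherwise. Follow the bags as they approach $z$ from distance $\rho$. If the scale of $\rho$ stays busy, a particle perturbed at that scale stays reserved long enough. If it becomes quiet, then near $z$ the bag looks like a single cut vertex. For this case we keep pointers to older particles. One of them varies like a distance function along a substantial part of the route to $z$, and we apply the two-bag argument to it. Thus a single case distinction handles every pair of vertices, and the total loss is polynomial in $N$.

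\subsection{Conclusion \& Open Problems}
The factorial in Theorem~\ref{thm:main} enters at one place, the pigeonhole argument that finds two particles with a common order on a bag. It would be interesting to replace it by $2^{O(k)}$. We prove no lower bounds here.

Our result concerns the flow--cut gap. As an approximation ratio it is weaker than what the lifted relaxations of~\cite{GTW,CKMSUV,CMV} achieve. In particular, we do not settle the question of~\cite{CKMSUV} whether a factor $2$ is possible in time $2^{O(k)}\poly(n)$.

\paragraph{Closest Prior Work:}
The following ideas are from~\cite{OAI}: particles and their averaging, the uniform Lipschitz bound, reservations, testing a gap between heights, perturbations that combine a distance function with padded noise, and reserving a particle while its scale occurs in the bag. Lemmas~\ref{lem:lip}, \ref{lem:marg} and~\ref{lem:bag} are versions of results there, and we include proofs. Sampling bag by bag goes back to~\cite{CKR}. What is new is the effective height (Theorem~\ref{thm:height}), the pointer schedule (Section~\ref{sec:schedule}) and the analysis built on them (Section~\ref{sec:far}).

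\section{Preliminaries}

\paragraph{Problem Definition}
Let $G=(V,E)$ be connected, with capacities $\cp_e$ and demands $\dm_{uv}$. Let $\Phi$ be the least ratio of crossing capacity to separated demand over all cuts, and let $\lambda$ be the value of a maximum concurrent flow. By linear programming duality,
\begin{equation}\label{eq:dual}
\lambda=\inf_{\ell>0}\ \frac{\sum_{e}\cp_e\,\ell_e}{\sum_{u,v}\dm_{uv}\,d_\ell(u,v)},
\end{equation}
where $d_\ell$ is the shortest-path metric for the lengths $\ell$. The flow--cut gap of $G$ is the supremum of $\Phi/\lambda$.

From now on we fix positive lengths, write $d=d_\ell$, and assume $|V|\ge 2$. Balls are closed, diameters are measured in $d$, and $d(x,\emptyset)=\infty$. A \emph{cut metric} is a nonnegative combination of the pseudometrics $|\one_S(u)-\one_S(v)|$ for $S\subseteq V$. Every cut metric embeds isometrically into $\ell_1$.

\paragraph{Tree decomposition}
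We use a rooted tree decomposition $(\tset,\{B_t\})$ with $|B_t|\le k+1$ in the following normal form (Lemma~\ref{lem:normal}). The nodes are the vertices of $G$ together with a root $\bot$. The root has $B_\bot=\emptyset$ and a single child. For every other node $t$, with parent $p(t)$, we have $B_t\setminus B_{p(t)}=\{t\}$.

A node counts as its own ancestor and descendant. Let $V_t$ be the union of the bags of all descendants of $t$. The following facts are proved in the appendix.
\begin{itemize}
\item[(T1)] All vertices of $B_t$ are ancestors of $t$. If $u$ is not a proper descendant of $t$ and $x\in V_t$, then every $u$--$x$ path meets $B_t$.
\item[(T2)] For a vertex $z$, the distance $d(z,B_t)$ does not increase as $t$ moves from $\bot$ to $z$.
\item[(T3)] Every nonempty set $C$ that induces a connected subgraph contains a \emph{top vertex}, which is an ancestor of all vertices of $C$.
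\end{itemize}

\paragraph{Padded partitions}
The proof of Theorem~\ref{thm:main} uses one outside result.

\begin{theorem}[\cite{FFIKLMZ}]\label{thm:pad}
There is $\gamma\in(0,1]$ with $1/\gamma=O(\log(k+1))$ such that the following holds for every graph of treewidth at most $k$ with edge lengths and every $\Delta>0$. There is a random partition of $V$ into clusters of diameter at most $\Delta$ in which each ball of radius $\gamma\Delta$ lies in a single cluster with probability at least $1/2$.
\end{theorem}

Balls induce connected subgraphs. We may therefore split the clusters into their components and assume that every cluster is connected.

\section{Algorithm and Effective Height}\label{sec:algo}
This section describes how a family of particles is turned into a cut metric, and proves the inequality that we use for lower bounds. Throughout the section, $N\ge2$ is an integer and $\Lambda\ge\diam(V)$ is a real number. We put $M=3N^2\Lambda$.

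\subsection{Algorithm Description and Overview}
A \emph{particle} is a function $V\to\mathbb R$. Two particles are \emph{aligned} on a set $A$ if $A$ can be ordered so that both are nondecreasing along it.

\begin{definition}[Launch]
Let $F_1,\dots,F_N$ be particles. A \emph{launch at $A$} chooses two of them, $F_a$ and $F_b$ with $a\ne b$, that are aligned on $A$. It also chooses a $1$-Lipschitz function $g$ with $g|_A=0$ and $|g|\le\Lambda$. It then replaces $F_a$ and $F_b$ by $f+g$ and $f-g$, where $f=(F_a+F_b)/2$.
\end{definition}

A \emph{plan} specifies, for each node $t$ and each child $c$ of $t$, a finite sequence of launches at $B_t$. It determines particles $F^t_1,\dots,F^t_N$ at every node. They are all zero at $\bot$, and those at $c$ arise from those at $t$ by performing the launches on the edge $tc$.

\begin{lemma}\label{lem:lip}
Every particle that occurs in a plan is $N$-Lipschitz and has absolute value at most $N\Lambda$.
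\end{lemma}
\begin{proof}
We maintain a representation $F_a=\sum_{b\ne a}G_{ab}$, where $G_{ab}=-G_{ba}$ is $1$-Lipschitz and $|G_{ab}|\le\Lambda$. Initially all $G_{ab}$ are zero. In a launch on $F_a$ and $F_b$, replace $G_{ab}$ by $g$. For every $l\notin\{a,b\}$, replace both $G_{al}$ and $G_{bl}$ by their average. Extend these changes antisymmetrically. The sums for $a$ and $b$ become $f+g$ and $f-g$, and all other sums are unchanged.
\end{proof}

Given a particle $F$ and a set $A$, a threshold $\tau\in[-M,M)$ labels each $v\in A$ by $\one[F(v)>\tau]$. The thresholds that give the same labeling form a half-open interval, which we call a \emph{cell} of $(F,A)$. Algorithm~\ref{alg:round} assigns a \emph{state} $(i,\tau)$ to every node and a label $x_v$ to every vertex.

\begin{algorithm}[ht]
\SetAlgoLined
\KwData{a plan}
Choose the state of $\bot$ uniformly from $\{1,\dots,N\}\times[-M,M)$\;
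\ForEach{child $c$ of a processed node $t$, using fresh randomness}{
Let $(i,\tau)$ be a copy of the state of $t$\;
Resample $\tau$ uniformly in its cell of $(F^t_i,B_t)$\;\label{line:refresh}
\ForEach{launch on the edge $tc$, in order, with indices $a,b$ and average $f$}{
If $i\in\{a,b\}$, resample $i$ uniformly from $\{a,b\}$, and resample $\tau$ uniformly in the cell of $(f,B_t)$ that gives the current labeling of $B_t$\;\label{line:launch}
}
Make $(i,\tau)$ the state of $c$ and set $x_c=\one[F^c_i(c)>\tau]$\;
}
\KwResult{the labels $(x_v)_{v\in V}$}
\caption{Sampling a cut from a plan}\label{alg:round}
\end{algorithm}

The cut metric of the plan is
\[
D(u,v)=2MN\cdot\Pr[x_u\ne x_v].
\]

\begin{lemma}\label{lem:marg}
The algorithm is well defined. The state $(i,\tau)$ of each node $t$ is uniformly distributed, and $x_v=\one[F^t_i(v)>\tau]$ for all $v\in B_t$. Consequently,
\[
D(u,v)=\sum_{i}|F^t_i(u)-F^t_i(v)|\quad\text{for }u,v\in B_t,
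\qquad\text{and}\qquad D\le N^2d .
\]
\end{lemma}
\begin{proof}
Line~\ref{line:refresh} preserves the uniform distribution and the labeling of $B_t$. For line~\ref{line:launch}, list $B_t$ as $p_1,\dots,p_m$ so that $F_a$ and $F_b$ are nondecreasing. For $F\in\{F_a,F_b,f\}$, every labeling that occurs is the indicator of a suffix $\{p_{l+1},\dots,p_m\}$. Its cell is $[F(p_l),F(p_{l+1}))$, where we read $F(p_0)=-M$ and $F(p_{m+1})=M$.

The length of this cell for $f$ is the average of its lengths for $F_a$ and $F_b$. In particular, the cell required in line~\ref{line:launch} is nonempty. Both $f+g$ and $f-g$ agree with $f$ on $B_t$. So, for each labeling, line~\ref{line:launch} maps the uniform measure on the two old cells to the uniform measure on two new cells of the same total length. As $B_c\subseteq B_t\cup\{c\}$, the first claims follow by induction.

Integrating over the state of $t$ gives the formula for $D(u,v)$. Every edge lies in a bag, so Lemma~\ref{lem:lip} and the triangle inequality give $D\le N^2d$.
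\end{proof}

\subsection{The New Concept: Effective Height}
Fix a vertex $z$. For an ancestor $t$ of $z$, let $m_t(i,\tau)$ be the probability that $x_z=1$ when the algorithm is continued from the state $(i,\tau)$ at $t$.

\begin{definition}[Effective height]
The \emph{effective height} of $z$ in particle $i$ at node $t$ is
\[
h^t_i=-M+\int_{-M}^{M}m_t(i,\tau)\,d\tau .
\]
\end{definition}

If no further launch used particle $i$, this would equal $F^t_i(z)$. In general it also accounts for all later averaging.

\begin{theorem}\label{thm:height}
Let $y\ne z$, and let $t$ be a node on the path from the lowest common ancestor of $y$ and $z$ to $z$. For every $i$:
\begin{enumerate}
\item[(a)] $|h^t_i-F^t_i(v)|\le N^2d(v,z)$ for all $v\in B_t$.
\item[(b)] If $c$ is the child of $t$ toward $z$ and no launch on $tc$ uses particle $i$, then $h^c_i=h^t_i$.
\item[(c)] $D(y,z)\ge\min_{v\in B_t}|h^t_i-F^t_i(v)|$.
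\end{enumerate}
\end{theorem}

We prove the theorem in two steps.

\subsection{Step 1: Conservation and Monotonicity}

\begin{proof}[Proof of Theorem~\ref{thm:height}(a) and (b)]
For $v\in B_t$ we have
\[
h^t_i-F^t_i(v)=\int_{-M}^M\bigl(m_t(i,\tau)-\one[F^t_i(v)>\tau]\bigr)\,d\tau .
\]
By Lemma~\ref{lem:marg}, this is $2MN$ times the expectation of $x_z-x_v$ restricted to the event that the index at $t$ is $i$. Its absolute value is at most $D(v,z)\le N^2d(v,z)$, which proves (a).

In the situation of (b), only line~\ref{line:refresh} acts on a state with index $i$. So $m_t(i,\cdot)$ is obtained by averaging $m_c(i,\cdot)$ over each cell of $(F^t_i,B_t)$, and the two functions have the same integral.
\end{proof}

\begin{lemma}\label{lem:mono}
The function $m_t(i,\cdot)$ is nonincreasing. If $t\ne z$, it is constant on each cell of $(F^t_i,B_t)$.
\end{lemma}
\begin{proof}
The second claim holds because of line~\ref{line:refresh}. The first is clear for $t=z$, where $m_z(i,\tau)=\one[F^z_i(z)>\tau]$.

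For $t\neq z$, couple two executions that start from $(i,\tau)$ and $(i,\tau')$ with $\tau\le\tau'$. In line~\ref{line:launch}, give both the same new index. In lines~\ref{line:refresh} and~\ref{line:launch}, give both the same new threshold if they have the same labeling of $B_t$. If their labelings differ, the new thresholds are in the same order as the old ones, because the cells are ordered by their suffixes. So the two executions reach $z$ with equal indices and ordered thresholds.
\end{proof}

\subsection{Step 2: From Heights to Separation}

\begin{proof}[Proof of Theorem~\ref{thm:height}(c)]
Write $h=h^t_i$, $m=m_t(i,\cdot)$, and $\delta=\min_{v\in B_t}|h-F^t_i(v)|$. If $t=z$, then $\delta=0$ by (a). So let $t\ne z$.

The vertex $y$ is not a descendant of the child of $t$ toward $z$. Hence $x_y$ and $x_z$ are independent given the state of $t$. Keeping only the states with index $i$, we get
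\begin{equation}\label{eq:unc}
D(y,z)\ge\int_{-M}^M\min\{m(\tau),1-m(\tau)\}\,d\tau .
\end{equation}

By (a) and Lemma~\ref{lem:lip}, $\delta\le N^2\Lambda$ and $|h|\le2N^2\Lambda$. So $h$ is at distance at least $\delta$ from $\pm M$ as well. The cell $[\alpha,\beta)$ containing $h$ therefore has $h-\alpha\ge\delta$ and $\beta-h\ge\delta$. By Lemma~\ref{lem:mono}, $m$ is constant on this cell. Recall that $\int_{-M}^M m=h+M$.

If $m\ge1/2$ on the cell, then $m\ge1/2$ on $[-M,\beta)$, and the right side of~\eqref{eq:unc} is at least
\[
\int_{-M}^{\beta}(1-m)\ge(\beta+M)-(h+M)\ge\delta .
\]
Otherwise $m<1/2$ on $[\alpha,M)$, and it is at least
\[
\int_{\alpha}^{M}m\ge(h+M)-(\alpha+M)\ge\delta .\qedhere
\]
\end{proof}

\section{A Plan with Few Reservations}
We now construct a random plan whose expected cut metric proves Theorem~\ref{thm:main}. Put
\[
R=(k+2)\Bigl(5\tbinom{k+1}{2}+1\Bigr),\qquad
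N=(k+1)!+2R+\lceil16/\gamma\rceil,\qquad
\Gamma=N^5,\qquad \Delta_j=\Gamma^j\quad(j\in\mathbb Z).
\]
Note that $N\ge16(k+1)\ge32$. Choose $J$ with $\Delta_{J-3}\ge\diam(V)$, and let $\Lambda=\Delta_J$. A \emph{scale} is an integer $j\le J$.

\subsection{Runs and Pointers}\label{sec:schedule}
Everything in this subsection is deterministic.

\begin{definition}[Busy scales and runs]
A scale $j<J$ is \emph{busy} at a node $t$ if two vertices of $B_t$ have distance in $(\Delta_{j-3},\Delta_{j+2}]$. The scale $J$ is busy at every node except $\bot$. A scale that is not busy is \emph{quiet}.

A \emph{run} of scale $j$ is a maximal connected set of nodes at which $j$ is busy. Runs of different scales are regarded as different. The \emph{base} of a run is the parent of its top node.
\end{definition}

The scale of a run is quiet at its base. Each pair of vertices makes five scales busy, so at most $5\binom{k+1}{2}+1$ scales are busy at any node.

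Each run will receive its own particle. The next definition selects the run that is responsible for the surroundings of a bag vertex at a given scale.

\begin{definition}[Pointers]\label{def:pointer}
For $v\in B_t$ and a scale $j$, define the run $\pi(t,v,j)$ by downward recursion on $j$.
\begin{itemize}
\item If $j$ is quiet at $t$, then $\pi(t,v,j)=\pi(t,v,j+1)$.
\item If $j$ is busy at $t$, consider the run of scale $j$ containing $t$, and let $s$ be its base. If $d(v,B_s)>2\Delta_j$, then $\pi(t,v,j)$ is this run. Otherwise $\pi(t,v,j)=\pi(s,v',j+1)$, where $v'$ is a fixed vertex of $B_s$ nearest to $v$.
\end{itemize}
\end{definition}

The recursion stops at $j=J$ at the latest, since the run of scale $J$ has base $\bot$ and $B_\bot=\emptyset$.

We define the set $\aset_t$ of runs \emph{reserved} at $t$ as follows. For each scale $j$ that is busy at $t$, it contains the run of scale $j$ through $t$. If $s$ is the base of this run, it also contains $\pi(s,v',j+1)$ for every $v'\in B_s$.

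\begin{lemma}\label{lem:schedule}
For every node $t$:
\begin{enumerate}
\item[(a)] $|\aset_t|\le R$.
\item[(b)] $\pi(t,v,j)\in\aset_t$ for all $v\in B_t$ and all scales $j$.
\item[(c)] If a run belongs to $\aset_t$, then its top node is an ancestor of $t$, and the run is reserved at every node from its top node to $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each busy scale contributes at most $k+2$ runs, which gives (a). Part (b) holds by definition if $j$ is busy at $t$, and follows by downward induction on $j$ if $j$ is quiet.

For (c), let $c$ be a child of $t$ and let $j$ be busy at $c$. If $j$ is also busy at $t$, it contributes the same runs to $\aset_c$ and to $\aset_t$. Otherwise it contributes a run with top node $c$, together with runs $\pi(t,v',j+1)$, which lie in $\aset_t$ by (b). So every member of $\aset_c$ has top node $c$ or belongs to $\aset_t$. Since $\aset_\bot=\emptyset$, (c) follows by induction.
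\end{proof}

\subsection{Noise}
Given a set $A$ and $\Delta>0$, define a random function $g_{\Delta,A}$ as follows. Draw a partition from Theorem~\ref{thm:pad}. On clusters that meet $A$, the function is zero. For every other cluster $C$, let $o_C$ be its top vertex, and draw $\xi_C$ and $\theta_C$ independently and uniformly from $[0,1]$. For $x\in C$, put
\[
b_C(x)=\min\Bigl\{1,\frac{2\,d(x,V\setminus C)}{\gamma\Delta}\Bigr\},\qquad
g_{\Delta,A}(x)=\frac{\gamma}{8}\,b_C(x)\bigl(\xi_C\Delta+\theta_C\,d(o_C,x)\bigr).
\]
The last factor lies in $[0,2\Delta]$, so $0\le g_{\Delta,A}\le\Delta$.

This function is $1$-Lipschitz. Within a cluster its Lipschitz constant is at most $\frac\gamma8(\frac4\gamma+1)\le1$. If $x$ and $x'$ lie in different clusters, both values lie in $[0,d(x,x')/2]$.

\paragraph{The plan.}
On the edge from $t$ to a child $c$, we treat the runs with top node $c$ one at a time. Call a particle \emph{free} if it is assigned neither to a run in $\aset_t$ nor to a run already treated on this edge. At least $N-2R>(k+1)!$ particles are free, so two free particles are aligned on $B_t$. Take the lexicographically first such pair. If the run has scale $j$, launch this pair with
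\[
g=\tfrac12\bigl(g_{\Delta_j,B_t}+g_{\Delta_{j-1},B_t}\bigr),
\]
using fresh independent randomness for both terms. Assign the particle $f+g$ to the run. It stays assigned for as long as the run is reserved, which is consistent by Lemma~\ref{lem:schedule}(c).

We write $F_\pi$ for the particle assigned to the run $\pi$. The construction has the following property.
\begin{itemize}
\item[(R)] Let $t$ be a proper ancestor of $t'$. Suppose $\pi$ is reserved at all nodes from $t$ to the parent of $t'$. Then its particle equals $F_\pi$ at all nodes from $t$ to $t'$, and no launch on the edges between them uses it.
\end{itemize}

\begin{lemma}\label{lem:noise}
Let $\pi$ be a run of scale $j$ with base $s$, and let $\Delta\in\{\Delta_{j-1},\Delta_j\}$. Let $z$ be a vertex with $d(z,B_s)>\Delta$. Let $C$ be the cluster of $z$ in the partition drawn for the term $g_{\Delta,B_s}$ of $\pi$, and let $o=o_C$. Fix at most $2k+2$ pairs $(x,x')$ with $d(x,z)\le\gamma\Delta/2$.

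With probability at least $1/4$, the cluster $C$ contains the ball of radius $\gamma\Delta$ around $z$, and each of the pairs satisfies
\[
|F_\pi(x)-F_\pi(x')|\ \ge\
\begin{cases}
\Delta/N^2 & \text{if } x'\notin C,\\[2pt]
|d(o,x)-d(o,x')|/(2N^2) & \text{if } x'\in C.
\end{cases}
\]
\end{lemma}
\begin{proof}
The cluster $C$ avoids $B_s$. It contains the ball with probability at least $1/2$, and then $b_C(x)=1$ for each pair. Condition on such a partition, on all randomness used before this launch, on the other noise term, and on the coefficients of the other clusters. Then $F_\pi(x)-F_\pi(x')$ is a constant plus $\frac{\gamma}{16}(\alpha\xi_C+\beta\theta_C)$, for some numbers $\alpha$ and $\beta$. Let $w=\max\{|\alpha|,|\beta|\}$.

If $x'\notin C$, then $\alpha=\Delta$, so $w\ge\Delta$. If $x'\in C$, write $b=b_C(x')$. Then $\alpha=(1-b)\Delta$ and $\beta=d(o,x)-b\,d(o,x')$, so
\[
|d(o,x)-d(o,x')|\le|\beta|+(1-b)\,d(o,x')\le|\beta|+|\alpha|\le2w .
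\]

Since $\gamma/16\ge1/N$, one of the two uniform variables has a coefficient of absolute value at least $w/N$. Hence $|F_\pi(x)-F_\pi(x')|<w/N^2$ has probability at most $2/N$. The union bound over the pairs gives at most $4(k+1)/N\le1/4$. So the claim holds with probability at least $\frac12\cdot\frac34$.
\end{proof}

Let $\overline D=\mathbb E[D]$, where the expectation is over the plan. This is again a cut metric, and $\overline D\le N^2d$ by Lemma~\ref{lem:marg}. It remains to bound $\overline D$ from below.

\subsection{Pairs in a Common Bag}

\begin{lemma}\label{lem:bag}
If $p,q\in B_t$, then $\overline D(p,q)\ge d(p,q)/(4\Gamma^3)$.
\end{lemma}
\begin{proof}
Assume $p\ne q$, and choose $j$ with $\Delta_j<d(p,q)\le\Delta_{j+1}$. Then $j<J$, and $j$ is busy at $t$. Let $\pi$ be the run of scale $j$ through $t$, with base $s$.

If both $p$ and $q$ were within $\Delta_{j-1}$ of $B_s$, then $j$ would be busy at $s$. So we may assume $d(p,B_s)>\Delta_{j-1}$. Apply Lemma~\ref{lem:noise} with $\Delta=\Delta_{j-1}$, $z=p$ and the pair $(p,q)$. The cluster of $p$ cannot contain $q$. With probability at least $1/4$, Lemma~\ref{lem:marg} therefore gives
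\[
D(p,q)\ge|F_\pi(p)-F_\pi(q)|\ge\Delta_{j-1}/N^2\ge\Delta_{j-2}\ge d(p,q)/\Gamma^3 .\qedhere
\]
\end{proof}

\subsection{Vertices Far from a Separating Bag}\label{sec:far}
We first show what the pointers achieve. At a quiet scale, they lead to a cluster in which distance from the top vertex behaves as if the nearby part of the bag were a cut vertex.

\begin{lemma}\label{lem:cone}
Let $j$ be quiet at $t$, let $v\in B_t$, and let $z$ be a vertex with $d(z,v)\le\Delta_j$. Suppose the run $\pi(t,v,j)$ has scale $l$ and base $s$. Then $l>j$ and $d(z,B_s)>\Delta_l$.

Moreover, let $C$ be a connected set of diameter at most $\Delta_l$ that contains the ball of radius $\gamma\Delta_l$ around $z$. Let $o$ be its top vertex, and let $x\in C\cap V_t$.
\begin{enumerate}
\item[(a)] If $d(x,z)>16\Delta_j$, then $d(o,x)\ge d(o,z)+d(x,z)/2$.
\item[(b)] If $d(x,z)\le16\Delta_j$, then $d(o,x)\ge d(o,v)+d(v,x)-2\Delta_{j-3}$.
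\end{enumerate}
\end{lemma}
\begin{proof}
Unfold Definition~\ref{def:pointer}. Since $j$ is quiet at $t$, we have $l>j$. We obtain nodes $s_j,\dots,s_{l-1}$ and vertices $v_i\in B_{s_i}$, with $(s_j,v_j)=(t,v)$, such that:
\begin{itemize}
\item the scale $i$ is quiet at $s_i$;
\item for $i>j$, the node $s_i$ is an ancestor of $s_{i-1}$, and $d(v_i,v_{i-1})\le2\Delta_i$;
\item $d(v_{l-1},B_s)>2\Delta_l$.
\end{itemize}
By induction, $d(z,v_i)\le3\Delta_i$. Hence $d(z,B_s)>2\Delta_l-3\Delta_{l-1}>\Delta_l$.

As $3\Delta_{l-1}\le\gamma\Delta_l$, we have $v_{l-1}\in C$. So $o$ is an ancestor of $v_{l-1}$, and hence of $s_{l-1}$. Fix a shortest path from $o$ to $x$, and put $w_l=o$. Since $x\in V_t\subseteq V_{s_i}$, (T1) lets us choose, for $i=l-1,\dots,j$ in turn, a vertex $w_i\in B_{s_i}$ on the part of this path between $w_{i+1}$ and $x$.

Let $i_0$ be the least $i\ge j$ with $d(x,z)\le16\Delta_{i+1}$. Then $i_0\le l-1$, because $x,z\in C$. We claim that
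\begin{equation}\label{eq:chain}
d(w_i,v_i)\le\Delta_{i-3}\quad\text{and}\quad d(w_i,z)\le4\Delta_i\qquad\text{for } i_0\le i\le l-1 .
\end{equation}
We use downward induction, starting from $d(w_l,z)\le\Delta_l$. Given $d(w_{i+1},z)\le4\Delta_{i+1}$, we have $d(w_i,x)\le d(w_{i+1},x)\le20\Delta_{i+1}$. Therefore
\[
d(w_i,v_i)\le d(w_i,x)+d(x,z)+d(z,v_i)\le39\Delta_{i+1}\le\Delta_{i+2}.
\]
Both $w_i$ and $v_i$ lie in $B_{s_i}$, where $i$ is quiet. This forces $d(w_i,v_i)\le\Delta_{i-3}$, and~\eqref{eq:chain} follows.

In case (a) we have $d(x,z)>16\Delta_{i_0}$, so $w=w_{i_0}$ satisfies $d(w,z)\le d(x,z)/4$. Thus
\[
d(o,x)=d(o,w)+d(w,x)\ge d(o,z)+d(x,z)-2d(w,z)\ge d(o,z)+d(x,z)/2 .
\]
In case (b) we have $i_0=j$. The shortest path then passes within $\Delta_{j-3}$ of $v$, which gives the claim.
\end{proof}

\begin{lemma}\label{lem:far}
Let $P$ be the lowest common ancestor of two distinct vertices $y$ and $z$. Then
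\[
\overline D(y,z)\ge d(z,B_P)/(4\Gamma^3).
\]
\end{lemma}
\begin{proof}
For a node $t$ on the path from $P$ to $z$, write $\rho_t=d(z,B_t)$. By (T2), $\rho_t$ is nonincreasing along the path, and $\rho_z=0$. We may assume $\rho_P>0$. Choose $j$ with $\Delta_{j-1}<\rho_P\le\Delta_j$; then $j<J$. It suffices to show that
\begin{equation}\label{eq:goal}
\Pr\bigl[D(y,z)\ge\Delta_{j-3}\bigr]\ge1/4 .
\end{equation}

\paragraph{Case 1: $j$ is busy at every node of the path with $\rho_t>\Delta_{j-2}$.}
Let $\pi$ be the run of scale $j$ through $P$, let $s$ be its base, and put $F=F_\pi$. Let $t'$ be the first node of the path with $\rho_{t'}\le\Delta_{j-2}$. By (R) and Theorem~\ref{thm:height}(b), the effective height $h$ of $z$ in the particle of $\pi$ is the same at $P$ and at $t'$. Apply Theorem~\ref{thm:height}(a) at $t'$ to a vertex of $B_{t'}$ nearest to $z$. With Lemma~\ref{lem:lip}, this gives $|h-F(z)|\le2N^2\Delta_{j-2}$.

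We have $d(z,B_s)\ge\rho_P>\Delta_{j-1}$. Apply Lemma~\ref{lem:noise} with $\Delta=\Delta_{j-1}$ and the pairs $(z,q)$ for $q\in B_P$. None of these $q$ can lie in the cluster of $z$. So with probability at least $1/4$, all $q\in B_P$ satisfy
\[
|h-F(q)|\ge\Delta_{j-1}/N^2-2N^2\Delta_{j-2}=(N^3-2N^2)\Delta_{j-2}\ge\Delta_{j-3}.
\]
Now~\eqref{eq:goal} follows from Theorem~\ref{thm:height}(c) at $P$.

\paragraph{Case 2: $j$ is quiet at some node $t_1$ of the path with $\rho_{t_1}>\Delta_{j-2}$.}
We first find a single run that stays reserved while the bags make substantial progress toward $z$. Let $t_1,\dots,t_m$ be, in order, all nodes from $t_1$ to the parent of $z$ at which $j$ is quiet. Put $t_{m+1}=z$. Let $u_i$ be a vertex of $B_{t_i}$ nearest to $z$, so that $u_{m+1}=z$. For $i\le m$ let $\pi_i=\pi(t_i,u_i,j)$.

The run $\pi_i$ is reserved at $t_i$ by Lemma~\ref{lem:schedule}(b). It is also reserved at every node strictly between $t_i$ and $t_{i+1}$. Indeed, these nodes lie in a run of scale $j$ with base $t_i$, and $\pi_i=\pi(t_i,u_i,j+1)$.

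By Lemma~\ref{lem:cone}, the bag at the base of $\pi_i$ is at distance more than $\Delta_j\ge\rho_{t_1}$ from $z$. By (T2), this base is a proper ancestor of $t_1$. So Lemma~\ref{lem:schedule}(c) shows that $\pi_i$ is reserved at all nodes from $t_1$ to the parent of $t_{i+1}$. In particular $\pi_i\in\aset_{t_1}$, and there are at most $R\le N$ distinct runs among the $\pi_i$.

The nonnegative numbers $\rho_{t_i}-\rho_{t_{i+1}}$ sum to $\rho_{t_1}$. Hence, for some run $\pi$, those with $\pi_i=\pi$ sum to at least $\rho_{t_1}/N$. Let $a$ and $b$ be the first and last indices with $\pi_i=\pi$, and put
\[
t=t_a,\qquad v=u_a,\qquad t'=t_{b+1},\qquad v'=u_{b+1},\qquad F=F_\pi .
\]
None of the choices of $\pi,t,t',v,v'$ depends on the random plan. We have
\begin{equation}\label{eq:progress}
d(v,v')\ge\rho_t-\rho_{t'}\ge\Delta_{j-2}/N=N^4\Delta_{j-3}.
\end{equation}
By (R) and Theorem~\ref{thm:height}(b), the effective height $h$ of $z$ in the particle of $\pi$ is the same at $t$ and at $t'$. Since $d(v,z)\le\Delta_j$, Theorem~\ref{thm:height}(a) and Lemma~\ref{lem:lip} give
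\begin{equation}\label{eq:hclose}
|h-F(z)|\le2N^2\Delta_j .
\end{equation}

Because $j$ is quiet at $t$, each vertex of $B_t$ is either within $\Delta_{j-3}$ of $v$ or at distance more than $\Delta_{j+2}$ from $v$. Call these vertices \emph{near} and \emph{remote}, respectively. If $t'\ne z$, classify the vertices of $B_{t'}$ in the same way with respect to $v'$. There are at most $2k$ remote vertices. Each of them lies in $V_t$ and is at distance more than $\Delta_{j+2}-\Delta_j$ from $z$.

Let $l>j$ be the scale of $\pi$. By Lemma~\ref{lem:cone}, and since $\Delta_j\le\gamma\Delta_l/2$, we may apply Lemma~\ref{lem:noise} with $\Delta=\Delta_l$ to the pair $(v,v')$ and to the pairs $(z,q)$ with $q$ remote. Assume that its conclusion holds, which has probability at least $1/4$. Let $C$ and $o$ be as in that lemma.

Consider a remote vertex $q$. If $q\notin C$, then $|F(z)-F(q)|\ge\Delta_l/N^2$. If $q\in C$, then Lemma~\ref{lem:cone}(a) gives $|F(z)-F(q)|\ge d(q,z)/(4N^2)$. Both bounds are at least $\Delta_{j+1}/N^2=N^3\Delta_j$. By~\eqref{eq:hclose},
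\begin{equation}\label{eq:remote}
|h-F(q)|\ge\Delta_j\qquad\text{for every remote }q .
\end{equation}

Next, $v'$ lies in $C\cap V_t$ and is within $\Delta_j$ of $z$. Lemma~\ref{lem:cone}(b) and~\eqref{eq:progress} give $d(o,v')-d(o,v)\ge\frac12N^4\Delta_{j-3}$. Hence
\[
|F(v)-F(v')|\ge\tfrac14N^2\Delta_{j-3}.
\]
So $h$ is at distance at least $\frac18N^2\Delta_{j-3}$ from one of $F(v)$ and $F(v')$. If $t'=z$, this holds for $F(v)$, because then $h=F(z)=F(v')$ by Theorem~\ref{thm:height}(a).

Take the corresponding bag, $B_t$ or $B_{t'}$. By Lemma~\ref{lem:lip}, each of its near vertices $q$ satisfies
\[
|h-F(q)|\ge\bigl(\tfrac18N^2-N\bigr)\Delta_{j-3}\ge\Delta_{j-3}.
\]
Its remote vertices satisfy~\eqref{eq:remote}. Theorem~\ref{thm:height}(c) at this bag gives $D(y,z)\ge\Delta_{j-3}$, which proves~\eqref{eq:goal}.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
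Let $y\ne z$, let $P$ be their lowest common ancestor, and put $r=d(y,z)$ and $\varepsilon=1/(32N^2\Gamma^3)$. If $y$ or $z$ is at distance at least $\varepsilon r$ from $B_P$, then Lemma~\ref{lem:far} gives
\[
\overline D(y,z)\ge\frac{r}{128N^2\Gamma^6}.
\]
Otherwise there are $p,q\in B_P$ with $d(y,p)<\varepsilon r$ and $d(z,q)<\varepsilon r$. Then $d(p,q)\ge r/2$. By Lemma~\ref{lem:bag} and $\overline D\le N^2d$,
\[
\overline D(y,z)\ge\overline D(p,q)-2N^2\varepsilon r\ge\frac{r}{8\Gamma^3}-\frac{r}{16\Gamma^3}=\frac{r}{16\Gamma^3}.
\]
In both cases $d/(128N^2\Gamma^6)\le\overline D\le N^2d$. The distortion is therefore at most $128N^4\Gamma^6=128N^{34}$. Finally, $N=(k+1)!+O(k^3)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Let $\alpha=128N^{34}$. For any positive lengths $\ell$, rescaling $\overline D$ gives a cut metric $D'$ with $d_\ell\le D'\le\alpha d_\ell$. Since $D'$ is a nonnegative combination of cuts,
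\[
\Phi\le\frac{\sum_{uv\in E}\cp_{uv}\,D'(u,v)}{\sum_{u,v}\dm_{uv}\,D'(u,v)}\le\alpha\cdot\frac{\sum_e\cp_e\,\ell_e}{\sum_{u,v}\dm_{uv}\,d_\ell(u,v)}.
\]
By~\eqref{eq:dual}, $\Phi\le\alpha\lambda$. The second statement follows because graphs that exclude a planar minor $H$ have treewidth $\poly(|V(H)|)$~\cite{CC}.
\end{proof}

\appendix
\section{Various Lemmas}

\begin{lemma}\label{lem:normal}
Every graph of treewidth at most $k$ has a tree decomposition of width at most $k$ in the normal form of Section~2. Such a decomposition satisfies (T1)--(T3).
\end{lemma}
\begin{proof}
Take a decomposition of width at most $k$, root it at a nonempty bag, and add a parent $\bot$ with an empty bag. Contract into its parent every node whose bag is contained in the parent's bag.

Suppose a bag $B$ has new vertices $v_1,\dots,v_m$ relative to its parent's bag $B'$. Replace the tree edge between them by a path with bags $(B\cap B')\cup\{v_1,\dots,v_i\}$ for $i=1,\dots,m$. Now every node other than $\bot$ introduces exactly one vertex. Every vertex is introduced exactly once, because its bags form a subtree. Name each node after the vertex it introduces.

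For (T1), the node $u$ is the top of the subtree of bags containing the vertex $u$. So $u\in B_t$ implies that $u$ is an ancestor of $t$. If $u$ is not a proper descendant of $t$, then $u$ lies in $B_t$ or in a bag outside the subtree of $t$. The bag $B_t$ separates such vertices from $V_t$.

For (T2), let $t$ be an ancestor of $t'$, and let $t'$ be an ancestor of $z$. No vertex of $B_t$ is a proper descendant of $t'$, and $z\in V_{t'}$. By (T1), every path from $B_t$ to $z$ meets $B_{t'}$.

For (T3), the bags that meet a connected set $C$ form a subtree. Let $t$ be its top node. The bag of the parent of $t$ misses $C$, so $B_t\cap C=\{t\}$. Every $u\in C$ lies in $B_u$, so $u$ belongs to this subtree and is a descendant of $t$.
\end{proof}

\end{document}
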